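\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\sG}{\mathsf G}
\newcommand{\bk}{\mathbf k}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Twinkling exponents for wave beams in random media]
{Twinkling Exponents and Intensity Tails in the Geometrical Optics Limit
for Wave Beams in Random Media}
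\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth exponents of all intensity moments in the
geometrical optics limit of the Gaussian white-noise model of beam
propagation, in two and three space dimensions. As the Fresnel number
$\ga$ tends to zero, the $m$-th absolute moment of the wave field is
$\ga^{-\nu(m)+o(1)}$, with an explicit exponent that is the same for every
smooth medium and every distance. This proves, for an extended random
medium, the universal twinkling law predicted by Berry in 1977. In three
dimensions, where the classification of caustics had supplied only
finitely many exponents, it gives a closed formula for all of them. We also
find the tail of the intensity distribution, which is a power law with
infinitely many breaks.
\end{abstract}

\maketitle

\section{Introduction}

A monochromatic beam crossing a weakly inhomogeneous medium, such as light
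in the atmosphere or sound in the ocean, obeys the parabolic wave equation
once backscattering is neglected. Measure the longitudinal variable $z$ and
the transverse variable $x\in\R^d$ in units $L_z$ and $L_x$. Let $k_0$ be
the wavenumber and $\ga=L_z/(k_0L_x^2)$ the Fresnel number. Over a long
path the refractive index acts as a white noise in $z$, and the amplitude
solves the It\^o--Schr\"odinger equation \cite{DP}, \cite{Fa}
\begin{equation}\label{eq}
d\Psi=\frac{i\ga}{2}\Delta\Psi\,dz+\frac{i}{\ga}\,\Psi\circ B(dz,x),
\qquad \Psi(0,x)=A_0(x)e^{iS_0(x)/\ga}.
\end{equation}
The product is in the Stratonovich sense, and $B$ is a real centered
Gaussian field with
\[
\E[B(z,x)B(z',x')]=\min(z,z')\int e^{i\bk\cdot(x-x')}\Phi(\bk)\,d\bk .
\]
Physical space has dimension $d+1$, and throughout $d=1$ or $d=2$. The
standard example is the Kolmogorov spectrum with outer scale $L_0$ and
inner scale $\ell_0$,
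\begin{equation}\label{kolm}
\Phi(\bk)=c\,(L_0^{-2}+|\bk|^2)^{-11/6}e^{-\ell_0^2|\bk|^2},\qquad d=2 .
\end{equation}
Our subject is the law of the intensity $I=|\Psi|^2$ in the geometrical
optics limit $\ga\to0$.

\subsection{Liouville equation and caustics}
Fannjiang \cite{Fa} derived the white-noise model for the Wigner
distribution. He showed that for $\ga\to0$ it becomes a Liouville equation
whose correlation functions of every order satisfy closed equations. That
convergence is in the weak $L^2$ topology of phase space and concerns mixed
states. It does not cover the coherent data in (\ref{eq}), and it does not
control the intensity at a point.

The obstruction is physical. The rays of a coherent wave form random
caustics \cite{Wh}, near which the ray density is not square integrable.
Only diffraction keeps the higher moments of $I$ finite. The resulting
extreme waves are studied in the physics literature under the name of
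branched flow \cite{Ka}, \cite{MFG}. The rigorous moment asymptotics of
\cite{GS} and \cite{BN} concern a different, weak-coupling regime, in which
the field becomes Gaussian and the moments stay bounded.

\subsection{Twinkling exponents}
Berry \cite{Be} (see also \cite{BU}) predicted that the moments diverge as
powers of the wavelength, with exponents that depend only on the dimension.
In his argument a caustic of a given type produces an amplitude
$\ga^{-\beta}$ with probability $\ga^{\sigma}$, and the type with the
largest $m\beta-\sigma$ dominates $\E|\Psi|^m$. Hannay \cite{Ha} developed
this principle into full asymptotic formulas for a one-dimensional phase
screen, and the exponents were tested experimentally in \cite{WBU}. For
$d=2$ the argument needs a list of the singularities of functions of two
variables, so it reached only the first few moments. To our knowledge the
prediction has not been proved for an extended medium in either dimension.

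We prove it for (\ref{eq}) and find all the exponents. For an incident
plane wave, any $z>0$ and any real $m>0$, we show that
$\E|\Psi(z,x)|^m=\ga^{-\nu(m)+o(1)}$, where
\begin{align}
\nu(m)&=\sum_{k\ge2}\frac{\big(m-\binom{k+1}{2}-1\big)_+}{k(k+1)}
&&(d=1),\label{nu1}\\
\nu(m)&=\sum_{k\ge2}
\frac{\big(m-\binom{k+2}{3}\big)_++\big(m-\binom{k+2}{3}-2\big)_+}{k(k+1)}
&&(d=2).\label{nu2}
\end{align}
The first exponents $\nu(2n)$ of the moments $\E I^n$ are
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccccccccccc}
n&2&3&4&5&6&7&8&9&10&11&12&13\\ \hline
d=1&0&\frac13&\frac34&\frac54&\frac95&\frac{12}5&3&\frac{11}3&\frac{13}3&5&\frac{40}7&\frac{45}7\\
d=2&0&\frac13&1&\frac53&\frac52&\frac72&\frac92&\frac{11}2&\frac{13}2&\frac{38}5&\frac{44}5&10
\end{array}
\]
Formula (\ref{nu1}) and the first entries for $d=2$ are Berry's predictions.

The proof does not classify caustics. An exact superposition of wave
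packets, together with a hypoelliptic diffusion on a group of jets, reduces
the upper bound to oscillatory integrals whose phase is a uniformly
distributed polynomial. Such integrals also occur in Tarry's problem. Its
convergence exponents are $\binom{k+1}2+1$ in one variable \cite{ACK} and
$\binom{k+2}3+2$ in two \cite{BGZZ}, and both reappear in
(\ref{nu1})--(\ref{nu2}). We need the exact rate of divergence below the
convergence exponent. We obtain it from the stationary set estimate of
\cite{BGZZ} and an integrability result for interpolation determinants
(Proposition~\ref{det}). For the lower bound we show that rays along which
the wave front is unusually well focused deliver their energy to regions of
high intensity.

\section{Formulation and main results}

\subsection{Assumptions on the medium and the incident wave}

\begin{assumption}
The function $\Phi\ge0$ is even and measurable, and
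$0<\int(1+|\bk|)^n\Phi(\bk)\,d\bk<\infty$ for every $n$.
\end{assumption}

\begin{assumption}
The phase $S_0$ is real and $A_0\not\equiv0$. The functions $A_0$ and
$\nabla S_0$ are smooth and bounded, and so are all their derivatives.
\end{assumption}

These cover (\ref{kolm}), plane waves and finite beams. No isotropy is
needed. The distance $z>0$ is fixed and usually omitted. Positive constants
$c,C$ never depend on $\ga$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

We call a family of random variables \emph{tame} if each moment is bounded
uniformly in $\ga\in(0,1]$ and in the other parameters of the family. An
event is \emph{overwhelming} if its complement has probability $O(\ga^n)$
for every $n$. By Chebyshev's inequality, for any $\ep'>0$, any $\ga^{-C}$
members of a tame family are all at most $\ga^{-\ep'}$ on an overwhelming
event.

\subsection{Wave packet formulation}
The ray issued from $y\in\R^d$ and its action solve
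\begin{equation}\label{ray}
dq=p\,dz,\qquad dp=\nabla B(dz,q),\qquad dS=\tfrac12|p|^2dz+B(dz,q),
\end{equation}
with $(q,p,S)=(y,\nabla S_0(y),S_0(y))$ at $z=0$. Since $q$ is $C^1$ in
$z$, the It\^o and Stratonovich integrals agree. The first two equations
generate a flow $\varphi$ of symplectic diffeomorphisms of $\R^{2d}$.
Differentiating (\ref{ray}) in $y$ shows that $\nabla_yS-(\partial_yq)^Tp$
is constant in $z$. Hence
\begin{equation}\label{dS}
\nabla_yS=(\partial_yq)^Tp .
\end{equation}

Let $\psi^y$ be the $L^2$ solution of the equation in (\ref{eq}) with
initial value $e^{-|x-y|^2/2\ga}\Psi(0,x)$. Define its profile $u$ by
\begin{equation}\label{packet}
\psi^y(x)=e^{i[S(y)+p(y)\cdot(x-q(y))]/\ga}\,
u\Big(\frac{x-q(y)}{\sqrt\ga};\,y\Big).
\end{equation}
As for deterministic potentials \cite{Hg}, $u$ is close to the Gaussian
\[
u^0(\xi;y)=\frac{A_0(y)}{\sqrt{\det X}}\,e^{\frac i2\xi\cdot YX^{-1}\xi},
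\qquad
\binom XY=D\varphi(y,\nabla S_0(y))
\binom{\mathrm{Id}}{\nabla^2S_0(y)+i\,\mathrm{Id}} .
\]
Because $D\varphi$ is symplectic, $X$ is invertible and $YX^{-1}$ is
symmetric with imaginary part $(XX^*)^{-1}$. The square root is taken
continuous in $z$.

\begin{lemma}[Appendix A]\label{tame}
The following are tame, uniformly in $y_0\in\R^d$, $\zeta_0\in\R^{2d}$ and
bounded $z$:
\begin{itemize}
\item[(i)] $\sup_{|y-y_0|\le1}(|q(y)-y|+|p(y)|)$, and
$\sup_{|\zeta-\zeta_0|\le1}|\partial^\alpha\varphi^{\pm1}(\zeta)|$ for each
$\alpha\neq0$;
\item[(ii)] $\sup_{|y-y_0|\le1}
\|\xi^\alpha\partial_\xi^{\alpha'}\partial_y^{\alpha''}u(\cdot\,;y)\|_2$
for each $\alpha,\alpha',\alpha''$;
\item[(iii)] $\ga^{-1/4}\|u(\cdot\,;y_0)-u^0(\cdot\,;y_0)\|_2$.
\end{itemize}
\end{lemma}

In particular, for all $m\ge1$ and $n$,
\begin{equation}\label{far}
\|\psi^y(x)\|_{L^m(\PP)}\le C_{m,n}\langle x-y\rangle^{-n}.
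\end{equation}
The $x$-derivatives obey the same bound up to a power of $\ga$. Therefore
\begin{equation}\label{sup}
\Psi(x)=(2\pi\ga)^{-d/2}\int\psi^y(x)\,dy
\end{equation}
converges and solves (\ref{eq}). If $A_0\in L^2$ it is, by linearity, the
usual solution. In general we take (\ref{sup}) as the definition of $\Psi$.

\subsection{The law of the wave front}
Fix $N\ge2$. Let $\cP$ be the space of real polynomials on $\R^d$ of degree
at most $N$ without constant term, and let $\cP_2\subset\cP$ consist of
those that also have no linear term. Norms and Lebesgue measure refer to
the coefficients.

For $\kappa\in\{0,\dots,d\}$ put $v=p-\kappa q$. Near a point $y$ where
$\partial_yv$ is invertible we may use $v$ as a coordinate. By (\ref{dS}),
the generating function
\begin{equation}\label{G}
G=p\cdot q-\tfrac\kappa2|q|^2-S\qquad\text{satisfies}\qquad\nabla_vG=q .
\end{equation}
Let $P_{y,\kappa}\in\cP$ be the Taylor polynomial of
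$G(v(y)+\cdot)-G(v(y))$, and let $P'_{y,\kappa}$ be its part in $\cP_2$.
Let $g_y$ be the jet of order $N-1$ at the origin of the symplectic map
\[
(a,b)\mapsto\varphi\big(y+a,\nabla S_0(y+a)+b\big)
-\varphi\big(y,\nabla S_0(y)\big),
\]
and let $|g_y|$ be the norm of its coefficients.

\begin{lemma}[Appendix B]\label{law}
There is $C$, depending on $N$ but not on $y$, with these properties.
\begin{itemize}
\item[(i)] For every Borel set $F\subset\cP$ and every $K\ge1$,
\[
\PP\{|g_y|\le K,\ P_{y,\kappa}\text{ is defined and lies in }F\}\le CK^C|F| .
\]
\item[(ii)] For every Borel subset $F$ of the unit ball of $\cP_2$,
\[
\PP\{|g_y|+|(\partial_yp)^{-1}|\le C,\ P'_{y,0}\in F\}\ge|F|/C .
\]
\end{itemize}
\end{lemma}

\subsection{The exponents}
Put $D_k=\binom{k+2}2$ and $T_k=\binom{k+2}3$. There are $D_k$
multi-indices $\alpha=(\alpha_1,\alpha_2)$ with $|\alpha|\le k$, and
\[
T_k=\sum_{|\alpha|\le k}\alpha_1=\sum_{|\alpha|\le k}\alpha_2
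=D_0+\dots+D_{k-1}.
\]
Let $\sigma$ be the continuous piecewise linear function on $[0,d/2)$ with
$\sigma(0)=0$ whose successive slopes, for $k=2,3,\dots$, are
\[
\tbinom{k+1}2+1=4,7,11,16,\dots\quad(d=1),\qquad
T_k,\,T_k+2=4,6,10,12,20,22,\dots\quad(d=2).
\]
Each slope of index $k$ is kept on an interval of length $1/(k(k+1))$.
The function $\sigma$ is convex, and (\ref{nu1})--(\ref{nu2}) say that
\begin{equation}\label{leg}
\nu(m)=\max_\beta\,[m\beta-\sigma(\beta)] .
\end{equation}

We parametrize the segments of index $k$ by $\beta=d/2-\sum_iw_i$, with
$\frac1{k+1}\le w_i\le\frac1k$. For $d=2$ we take $w_2=\frac1k$ on the
segment of slope $T_k$, and $w_1=\frac1{k+1}$ on the segment of slope
$T_k+2$. Thus $w_1\le w_2$. Then
\begin{equation}\label{sig}
\sigma(\beta)=\begin{cases}
k-\big(\binom{k+1}2+1\big)w_1,& d=1,\\[2pt]
D_k-1-T_kw_1-(T_k+2)w_2,& d=2 .
\end{cases}
\end{equation}
Indeed, the right side vanishes at $\beta=0$, is continuous, and has the
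required slopes. If $m$ is the slope of a segment, the maximum in
(\ref{leg}) is attained on that segment. So
\begin{equation}\label{lam}
\lambda(m):=\frac{md}2-\nu(m)=\begin{cases}
k,& d=1,\ m=\binom{k+1}2+1,\\
D_k-1-\frac2k,& d=2,\ m=T_k,\\
D_k-1+\frac2{k+1},& d=2,\ m=T_k+2 .
\end{cases}
\end{equation}

\subsection{Main theorems}

\begin{theorem}[Moments]\label{thm1}
Let $d\in\{1,2\}$, let Assumptions 1 and 2 hold, and let $z>0$. For every
real $m>0$,
\[
\sup_x\E|\Psi(z,x)|^m=\ga^{-\nu(m)+o(1)}\qquad\text{as }\ga\to0,
\]
where $\nu$ is given by (\ref{nu1})--(\ref{nu2}).
\end{theorem}

\begin{theorem}[Tails]\label{thm2}
Under the same hypotheses, for every $\beta\in[0,d/2)$,
\[
\sup_x\PP\{|\Psi(z,x)|\ge\ga^{-\beta}\}=\ga^{\sigma(\beta)+o(1)}
\qquad\text{as }\ga\to0 .
\]
\end{theorem}

For the plane wave $\Psi(0,\cdot)=1$ the field is statistically
homogeneous, so both statements hold at every $x$ without the supremum.

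\begin{remark}
For $d=2$ the corners of $\sigma$ have the weights $w$ of the singularities
$s^k+t^k$ and $s^{k+1}+t^k$. These are $A_1$, $A_2$, $D_4$, $E_6$, $X_9$,
$W_{12}$, $N_{16}$, and so on. No other caustic gives a larger exponent for
any moment. On a doubly logarithmic plot the tail of $I$ has the slopes
$-2,-3,-5,-6,-10,-11,\dots$, with the first break at $I=\ga^{-1/3}$.
\end{remark}

\begin{remark}
The term $o(1)$ depends on the medium, the incident wave, $z$, and $m$ or
$\beta$. Logarithmic factors are not resolved. In particular, for the
scintillation index we obtain only that it grows more slowly than every
power of $1/\ga$. The white-noise limit is taken before $\ga\to0$, and the
inner scale is held fixed.
\end{remark}

\section{Proof of Theorems 1 and 2}

Besides standard stochastic analysis we use three known results.

\smallskip\noindent
(A) \emph{Stationary sets} \cite[Theorem 1.1]{BGZZ}. For a real polynomial
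$P$ of degree at most $N$,
\[
\Big|\int_{[-1,1]^d}e^{iP/\ga}dx\Big|\le C_{d,N}\sup_{h\in\R}
\big|\{x\in[-1,1]^d:|P(x)-h|\le\ga\}\big| .
\]

\noindent
(B) \emph{Singularity exponents.} For a polynomial $\Theta$ on $\C^n$, let
$c_x(\Theta)$ be the supremum of the $c$ for which $|\Theta|^{-2c}$ is
integrable near $x$. It is lower semicontinuous under locally uniform
convergence of $\Theta$ \cite[Theorem 0.2(3)]{DK}. If $\Theta$ and $x$ are
real and $0<c<c_x(\Theta)$, then $|\Theta|^{-c}$ is integrable near $x$ in
$\R^n$. This follows from resolution of singularities over $\R$; see
\cite[Corollaries 1 and 2]{Sa}.

\smallskip\noindent
(C) \emph{C\'ordoba's maximal inequality} \cite{Co}. Let $a\ge b>0$. The
maximal average over all $a\times b$ rectangles centered at a point, with
arbitrary orientation, has norm at most $C\sqrt{\log(2a/b)}$ on
$L^2(\R^2)$.

\subsection{Polynomial phases}
Let $V$ be a finite-dimensional space of real polynomials on $\R^2$, with a
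chosen basis, and let $m\ge\dim V$. Evaluate the basis at
$x_1,\dots,x_m$, and let $\Delta_V(x_1,\dots,x_m)$ be the largest absolute
value of a minor of size $\dim V$ of the resulting matrix. A change of
basis multiplies $\Delta_V$ by a constant.

\begin{proposition}\label{det}
Suppose that, for every irreducible real polynomial $Q$ of degree at least
two,
\begin{equation}\label{count}
m\ge\dim V+\sum_{j\ge2}\dim V^j,\qquad
V^j:=\{f\in V:Q^j\text{ divides }f\}.
\end{equation}
Let $0<\ep<1$, and let $\cM$ be a weakly compact set of probability
measures on $[-1,1]^2$, each of which gives zero mass to every line. Then
there is a bounded open set $U\subset(\R^2)^m$ with
\[
\int_U\Delta_V^{\ep-1}<\infty\qquad\text{and}\qquad
\inf_{\mu\in\cM}\mu^{\otimes m}(U)>0 .
\]
\end{proposition}

\begin{proof}
For open $U$ the map $\mu\mapsto\mu^{\otimes m}(U)$ is lower
semicontinuous. By compactness it is enough to find, for each $\mu\in\cM$,
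a point of $(\supp\mu)^m$ near which $\Delta_V^{\ep-1}$ is integrable. A
finite union of such neighborhoods then serves as $U$.

If no nonzero element of $V$ vanishes on $\supp\mu$, there is such a point
with $\Delta_V\ne0$. Otherwise some nonzero element of $V$ has an
irreducible factor $Q$ with $\mu\{Q=0\}>0$. Then $\deg Q\ge2$ and
$V^1\neq0$. The measure $\mu$ has no atoms, and the curve $Q=0$ has
finitely many singular points. So
\[
\Gamma=\supp\mu\cap\{Q=0,\ \nabla Q\ne0\}
\]
is infinite. By B\'ezout's theorem, a polynomial that vanishes on $\Gamma$
is divisible by $Q$.

Let $h_j=\dim(V^j/V^{j+1})$, and let $j_*$ be the largest $j$ with
$V^j\ne0$. Choose a basis $Q^jf_{jl}$ of $V$ adapted to the filtration,
with $0\le j\le j_*$ and $1\le l\le h_j$. For each $j$ the $f_{jl}$ are
linearly independent on $\Gamma$. Hence there are points $y_{jl}\in\Gamma$
with $\det\big(f_{jl'}(y_{jl})\big)_{l,l'}\ne0$. We call $j$ the level.

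Form a configuration that contains $\max(1,j)$ copies of each $y_{jl}$.
It has
\[
h_0+\sum_{j\ge1}jh_j=\dim V+\sum_{j\ge2}\dim V^j\le m
\]
entries. Complete it arbitrarily to a point $x^*\in(\supp\mu)^m$. Move the
$i$-th copy of $y_{jl}$ to $y_{jl}+\tau^{j_*+1-j}v_{jli}$, where
$v_{jli}\in\C^2$. Move each remaining entry by $\tau$ times a further free
variable.

Select one copy $i(j,l)$ of each $y_{jl}$ and consider the corresponding
minor. Its entry in row $(j,l)$ and column $(j',l')$ is
\[
\tau^{(j_*+1-j)j'}\Big[\big(\nabla Q(y_{jl})\cdot v_{jl\,i(j,l)}\big)^{j'}
f_{j'l'}(y_{jl})+O(\tau)\Big].
\]
The rows and the columns have the same levels with the same multiplicities.
So in each term of the determinant $\sum jj'\le\sum j^2$, with equality
only if the permutation preserves levels. The lowest power of $\tau$
therefore comes from the diagonal blocks alone. Its coefficient is a
nonzero multiple of
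$\prod_{j,l}\big(\nabla Q(y_{jl})\cdot v_{jl\,i(j,l)}\big)^j$.

Let $\Theta$ be the product of these minors over all
$M=\prod_{j\ge1}j^{h_j}$ selections. A copy of level $j\ge1$ is selected
$M/j$ times. Hence, after division by a power of $\tau$, the polynomial
$\Theta$ in the variables $v$ converges as $\tau\to0$ to a nonzero multiple
of
\[
\prod_{j\ge1}\prod_{l,i}\big(\nabla Q(y_{jl})\cdot v_{jli}\big)^M .
\]
The linear forms are independent, so this limit has singularity exponent
$1/M$ at $0$. For $\tau\ne0$ the substitution is an affine isomorphism, and
the exponent equals $c_{x^*}(\Theta)$. By (B), $c_{x^*}(\Theta)\ge1/M$.
Since $\Delta_V\ge c|\Theta|^{1/M}$, the second part of (B) finishes the
proof.
\end{proof}

Write $J_\ga(P)=\int_{[-1,1]^d}e^{iP/\ga}dx$.

\begin{proposition}\label{poly}
Let $m$ be a slope of $\sigma$ of index $k$, and let $N\ge k+1$. For every
$\ep>0$,
\[
\int_{P\in\cP,\ |P|\le1}|J_\ga(P)|^m\,dP\le C_{\ep,N}\,\ga^{\lambda(m)-\ep}.
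\]
\end{proposition}

\begin{proof}
We may assume $\ga\le1/2$. Put $\lambda=\lambda(m)$ and $L=\log(1/\ga)$.

\smallskip
\emph{Step 1: $d=2$ and $k=2$.} Here $m=2n$ with $n=2,3$, and
$\lambda=4,\,17/3$ respectively. Majorize the indicator of $|P|\le1$ by a
nonnegative integrable function with compactly supported Fourier transform,
and expand $|J_\ga|^{2n}$. The integral is then at most $C$ times the
volume of the set of $x_1,\dots,x_n,y_1,\dots,y_n\in[-1,1]^2$ with
\[
\sum_jx_j^\alpha-\sum_jy_j^\alpha=O(\ga),\qquad1\le|\alpha|\le3 .
\]

Let $n=2$. Then $x_2=y_1+y_2-x_1+O(\ga)$. The quadratic conditions give
$\ell(x_1-y_1)\,\ell(x_1-y_2)=O(\ga)$ for every linear form $\ell$ of norm
one, and hence $|x_1-y_1||x_1-y_2|=O(\ga)$. The volume is $O(\ga^4L)$.

Let $n=3$. The two centroids agree within $O(\ga)$, which gives a factor
$\ga^2$. Write the position of $x_j$ relative to its centroid as
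$(\re\omega^j\zeta_1,\re\omega^j\zeta_2)$, where $\omega=e^{2\pi i/3}$ and
$\zeta_1,\zeta_2\in\C$. Define $\zeta_1',\zeta_2'$ from the $y_j$ in the
same way. The central moments of orders two and three agree within
$O(\ga)$. Thus $|\zeta_i|^2$, $\re\zeta_1\bar\zeta_2$ and $\re\zeta_i^3$
differ from their primed versions by $O(\ga)$.

By symmetry let $|\zeta_1|$ be the largest of the four moduli. The region
$|\zeta_1|\le C\ga^{1/2}$ has volume $O(\ga^4)$ in $\C^4$. Divide the rest
into $O(L)$ dyadic regions $|\zeta_1|\asymp|\zeta_1'|\asymp\varrho$. Put
\[
\zeta_2=(a+ib)\zeta_1/|\zeta_1|,\qquad
\zeta_2'=(a'+ib')\zeta_1'/|\zeta_1'| .
\]
Given $\zeta_1$ and $\zeta_1'$, the conditions $|a|\le C\varrho$ and
$|\zeta_1|a-|\zeta_1'|a'=O(\ga)$ confine $(a,a')$ to area $O(\ga)$. Then
$b^2-b'^2$ lies in an interval of length $O(\ga)$, which confines $(b,b')$
to area $O(\ga L)$. The pair $(|\zeta_1|^2,|\zeta_1'|^2)$ ranges over area
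$O(\varrho^2\ga)$. Finally, the arguments $\theta,\theta'$ of
$\zeta_1,\zeta_1'$ satisfy
$\cos3\theta-\cos3\theta'=O(\ga\varrho^{-3})$. The left side is a product
of two sines, so this set has measure $O((\ga\varrho^{-3})^{2/3})$. The
powers of $\varrho$ cancel, and the total volume is $O(\ga^{17/3}L^2)$.

\smallskip
\emph{Step 2: reduction to sublevel sets.} In the remaining cases we allow
$P$ a constant term and put $Z=Z(P)=\{x\in[-1,1]^d:|P(x)|\le2\ga\}$. The
set $\{|P-h|\le\ga\}$ lies in $Z(P-h')$ whenever $|h-h'|\le\ga$. By (A),
$|J_\ga(P)|^m\le C\ga^{-1}\int|Z(P-h')|^mdh'$. So it is enough to prove,
for small $\ep$, that
\begin{equation}\label{Z}
\int_{|P|\le C}|Z(P)|^m\,dP\le C_\ep\,\ga^{\lambda+1-C\ep},
\end{equation}
with $C$ independent of $\ep$. Since $\lambda\le m$, we may discard the $P$
with $|Z|\le\ga^2$.

\smallskip
\emph{Step 3: $d=1$.} This is essentially the count behind \cite{ACK}. The
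set $Z$ has at most $N+1$ components, so it contains a dyadic interval of
length $a\ge c|Z|$. Fix such an interval and evaluate $P$ at $k+1$ equally
spaced points in it. By the Vandermonde formula, the $P$ for which it lies
in $Z$ have measure at most
$C\ga^{k+1}a^{-k(k+1)/2}=C\ga^{k+1}a^{1-m}$. There are $2/a$ intervals of
length $a$ and $O(L)$ lengths. This gives (\ref{Z}).

\smallskip
\emph{Step 4: $d=2$ and $k\ge3$; choice of a parallelogram.} We use an
affine version of the two-ends reduction of Wolff \cite{Wo}. Choose a
convex set $H\subset[-1,1]^2$ that maximizes $|Z\cap H||H|^{-\ep}$ up to a
factor $2$. Comparison with the whole square gives
$|Z|\le C|Z\cap H|^{1-\ep}$. For $\ep\le1/2$ it follows that
\begin{equation}\label{ZH}
|Z\cap H|\ge c\ga^4,\qquad |Z|\le C\ga^{-4\ep}|Z\cap H| .
\end{equation}
After possibly exchanging the coordinates, a diameter of $H$ has slope at
most one in absolute value. Then $H\subset A([-1,1]^2)$ for a map
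\[
A(s,t)=(s_0+as,\ t_0+\theta as+bt),
\]
where $a,b$ are dyadic, $c\ga^4\le b\le a\le C$, $ab\le C|H|$, and
$|s_0|,|t_0|,|\theta|\le C$. After doubling $a$ and $b$ we may round $s_0$,
$t_0$ and $\theta$ to multiples of $a/10$, $b/10$ and $b/(10a)$. For each
of the $O(L^2)$ pairs $(a,b)$ there are then $O(b^{-2})$ maps $A$.

Let $\mu$ be normalized Lebesgue measure on $A^{-1}(Z\cap H)$. If $\Sigma$
is an open strip of width $\delta$, then $H\cap A\Sigma$ is convex and has
area at most $C\delta|H|$. By the choice of $H$,
$\mu(\Sigma)\le2(C\delta)^\ep$. The probability measures on the square that
satisfy this bound for all open strips form a weakly compact set $\cM$, and
they give zero mass to lines.

\smallskip
\emph{Step 5: application of Proposition~\ref{det}.} Put
\[
\Lambda_0=\{\alpha:|\alpha|\le k\},\qquad
\Lambda_-=\Lambda_0\setminus\{(0,k)\},\qquad
\Lambda_+=\Lambda_0\cup\{(k+1,0)\}.
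\]
Let $V_\Lambda$ be the span of the monomials with exponents in $\Lambda$.
Take $V=V_{\Lambda_0}$ if $m=T_k$, and $V=V_{\Lambda_+}$ if $m=T_k+2$. For
$k\ge3$ we have $D_k=D_{k-1}+k+1\le D_{k-1}+D_{k-2}+1$. With $D_j=0$ for
$j<0$, the right side of (\ref{count}) is at most
\[
D_k+D_{k-4}+D_{k-6}+\dots\le T_k,\qquad\text{respectively}\qquad
D_k+1+D_{k-3}+D_{k-5}+\dots\le T_k+2 .
\]
So Proposition~\ref{det} applies and gives a set $U$ that does not depend
on $P$ or $\ga$. From $\mu^{\otimes m}(U)\ge c$ and (\ref{ZH}) we obtain
\begin{equation}\label{sumA}
|Z|^m\le C_\ep\,\ga^{-4m\ep}\sum_A(ab)^m
\int_U\mathbf 1\{|P(Ax_i)|\le2\ga,\ 1\le i\le m\}\,dx .
\end{equation}

Fix $A$ and $x\in U$, and let $W$ be the measure of the set of $|P|\le C$
for which the indicator equals one. Translations and shears preserve
Lebesgue measure on polynomials, and here they change norms by bounded
factors. After this change of variables, $P\circ A$ has the coefficients
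$a^{\alpha_1}b^{\alpha_2}P_\alpha$. Integrate first over the $P_\alpha$
with $\alpha\in\Lambda$. This gives
\[
W\le\frac{CM_\Lambda}{\Delta_{V_\Lambda}(x)},\qquad
M_\Lambda=\prod_{\alpha\in\Lambda}\frac{\ga}{a^{\alpha_1}b^{\alpha_2}} .
\]
If $V_\Lambda\subset V$, then $\Delta_V\le C\Delta_{V_\Lambda}$ on $U$ by
Laplace expansion. Also
\[
M_{\Lambda_0}=\ga^{D_k}(ab)^{-T_k},\qquad
M_{\Lambda_-}=M_{\Lambda_0}\,b^k/\ga,\qquad
M_{\Lambda_+}=M_{\Lambda_0}\,\ga/a^{k+1}.
\]
If $m=T_k$, take the geometric mean of the bounds for $\Lambda_0$ and
$\Lambda_-$, with weight $2/k$ on $\Lambda_-$. If $m=T_k+2$, use
$\Lambda_0$ and $\Lambda_+$, with weight $2/(k+1)$ on $\Lambda_+$. By
(\ref{lam}), both cases give
\[
W\le CM_*/\Delta_V(x),\qquad
M_*=\ga^{\lambda+1}(ab)^{-m}b^2\ge c\ga^{\lambda+1}.
\]
Since also $W\le C$, we get
$W\le C_\ep\ga^{-(\lambda+1)\ep}M_*\Delta_V(x)^{\ep-1}$. Integrate
(\ref{sumA}) in $P$. Each map $A$ contributes at most
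$C_\ep\ga^{\lambda+1-C\ep}b^2$, and the count in Step 4 gives (\ref{Z}).
\end{proof}

\subsection{The upper bound}
In this subsection and the next, $\ep>0$ is small and $r=\ga^\ep$. We put
$K=\ga^{-\ep'}$ and take $\ga$ small. Each argument uses finitely many of
the quantities in Lemma~\ref{tame}, and their number does not depend on
$\ep'$. Let $\cG$ be an overwhelming event on which those in (i) and (ii)
are at most $K$ for $|y|,|\zeta|\le1/\ga$, and the one in (iii) is at most
$K$ for $y_0=0$. Exponents $C$ in $K^C$ may depend on $\ep$ but not on
$\ep'$. We choose $\ep'$ last, so small that every such power that occurs
is at most $r^{-1/4}$. Exponents $C$ in $r^C$ do not depend on $\ep$.

\begin{proposition}\label{upper}
For every $m>0$, $\ \sup_x\E|\Psi(x)|^m\le\ga^{-\nu(m)-o(1)}$.
\end{proposition}

\begin{proof}
The function $\nu$ vanishes on $[0,4]$ and is affine between consecutive
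slopes of $\sigma$. By H\"older's inequality we may assume that $m$ is a
slope, of index $k$. All constants are uniform under translation of the
data, so we take $x=0$. Let $N\ge\max(k+1,\,2d+1+2/\ep)$.

Insert into (\ref{sup}) a smooth partition of unity $\chi((y-y_0)/r)$,
$y_0\in r\mathbb Z^d$, with $\chi$ compactly supported. Call the resulting
terms $\Psi_{y_0}$. By (\ref{far}), the terms with $|y_0|>1/r$ and the
complement of $\cG$ contribute $O(1)$ to the $L^m(\PP)$ norm. There remain
$O(r^{-2d})$ terms. Fix one of them. If $|q(y_0)|>1$, then on $\cG$ it is
$O(1)$ by the decay of $u$. So assume $|q(y_0)|\le1$.

Let $q'$ and $p'$ be the derivatives of $q$ and $p$ at $y_0$. They form the
first $d$ columns of a symplectic matrix of norm at most $K^C$. Hence
$q'^Tp'$ is symmetric and
\[
|\det(p'-iq')|^2=\det(p'^Tp'+q'^Tq')\ge K^{-C}.
\]
The polynomial $\kappa\mapsto\det(p'-\kappa q')$ has degree at most $d$. By
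Lagrange interpolation, $|\det(p'-\kappa q')|\ge K^{-C}$ for some
$\kappa\in\{0,\dots,d\}$. Let $\cG_\kappa$ be the part of
$\cG\cap\{|q(y_0)|\le1\}$ where this holds for a given $\kappa$.

On $\cG_\kappa$ the map $y\mapsto v$ has an inverse on a ball of radius
$K^{-C}$ about $v(y_0)$. The inverse and $G$ have derivatives of orders
$1,\dots,N+1$ bounded by $K^C$ there. Shift $v$ and $G$ so that both vanish
at $y_0$. The support of the cutoff is then mapped into $|v|\le r^{1/2}$.
Put $P=P_{y_0,\kappa}$. By the choice of $N$, the function $G-P$ and its
derivatives up to order $2d+1$ are at most $\ga$ on that ball.

Write $e^{-i\kappa|\xi|^2/2}u(\xi;y)=\int\tilde u(\eta;y)e^{i\eta\cdot\xi}d\eta$.
By (\ref{packet}) and (\ref{G}),
\[
|\Psi_{y_0}|=(2\pi\ga)^{-d/2}\Big|\iint a_\eta(v)\,
e^{-i(P+\sqrt\ga\,\eta\cdot\nabla P)(v)/\ga}\,dv\,d\eta\Big|,
\]
where, with $y=y(v)$,
\[
a_\eta(v)=\chi\Big(\frac{y-y_0}r\Big)\,\tilde u(\eta;y)\,|\det\partial_vy|\,
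e^{-i(1+\sqrt\ga\,\eta\cdot\nabla)(G-P)(v)/\ga}.
\]
The function $a_\eta$ is supported in $[-1,1]^d$. Its derivatives up to
order $2d$ are at most $K^Cr^{-2d}\langle\eta\rangle^{-2d}$. Hence
$a_\eta(v)=\int\hat a_\eta(\zeta)e^{i\zeta\cdot v}d\zeta$ with
$|\hat a_\eta(\zeta)|\le r^{-C}\langle\eta\rangle^{-2d}\langle\zeta\rangle^{-2d}$.
Consequently, on $\cG_\kappa$,
\begin{equation}\label{red}
|\Psi_{y_0}|\le\ga^{-d/2}r^{-C}\iint
\frac{|J_\ga(P_{\eta,\zeta})|}{\langle\eta\rangle^{2d}\langle\zeta\rangle^{2d}}
\,d\eta\,d\zeta,\qquad
P_{\eta,\zeta}=P+\sqrt\ga\,\eta\cdot\nabla P-\ga\,\zeta\cdot v .
\end{equation}

The region $\max(|\eta|,|\zeta|)>\ga^{-1/2}$ contributes $O(\ga^{d/2})$ to
the integral. Fix $(\eta,\zeta)$ outside this region. Modulo constants, the
map $P\mapsto P_{\eta,\zeta}$ is affine with unipotent linear part, so it
preserves measure. By Lemma~\ref{law}(i), the law of $P_{\eta,\zeta}$
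restricted to $\cG_\kappa$ has density at most $K^C$ on $\cP$. It is
supported in a ball of radius $K_1=K^C$. Since
$J_\ga(K_1P)=J_{\ga/K_1}(P)$, Proposition~\ref{poly} gives
\[
\E\big[|J_\ga(P_{\eta,\zeta})|^m;\,\cG_\kappa\big]
\le K^C\ga^{\lambda(m)-\ep}.
\]
Apply Minkowski's inequality to (\ref{red}), and sum over $\kappa$ and
$y_0$. We obtain $\E|\Psi(0)|^m\le r^{-C}\ga^{-\nu(m)}$, and $\ep$ is
arbitrary.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{lower}
For every $\beta\in(0,d/2)$ there is $c_1>0$ such that
\[
\sup_x\E\big[|\Psi(x)|^2;\ |\Psi(x)|\ge c_1\ga^{-\beta}\big]
\ge\ga^{\sigma(\beta)-2\beta+o(1)} .
\]
\end{proposition}

\begin{proof}
Translate so that $A_0(0)\ne0$. Let $k$ and $w$ correspond to $\beta$ as in
(\ref{sig}). Take $N=k+1$, $\kappa=0$ and $\ep<1/(10k)$.

\smallskip
\emph{Step 1: well focused rays.} For a small constant $c_0$ let
\[
F_0=\{P\in\cP_2:\ |P_\alpha|\le c_0\min(1,\ga^{1-w\cdot\alpha})
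\text{ for all }\alpha\}.
\]
Put $F=F_0$ if $d=1$, and
$F=\{P(s,t+\theta s):P\in F_0,\ |\theta|\le1\}$ if $d=2$. The set $F$ lies
in the unit ball. Each $P\in F$ satisfies $|P|\le\ga/4$ on some rectangle
$R$ centered at $0$ with sides $\ga^{w_1},\ga^{w_2}$. For $d=1$, $R$ is an
interval of length $\ga^{w_1}$. In both cases $|R|=\ga^{d/2-\beta}$.

For $d=2$, the shear preserves volume and $P_{(0,k)}$, and it adds
$k\theta P_{(0,k)}$ to $P_{(1,k-1)}$. Consider the half of $F_0$ on which
$|P_{(0,k)}|\ge\frac12c_0\ga^{1-kw_2}$. Its images for values of $\theta$
at distance at least $4\ga^{w_2-w_1}$ are disjoint. Thus
$|F|\ge c\ga^{w_1-w_2}|F_0|$.

In either dimension
$|F_0|=c\prod_{2\le|\alpha|\le k}\ga^{1-w\cdot\alpha}$. Summing the
exponents and using (\ref{sig}) gives $|F|\ge c\ga^{\sigma(\beta)-2\beta}$.
Let $\Omega$ be the random set of $|y|\le r^2$ for which the event in
Lemma~\ref{law}(ii) occurs. Then
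\begin{equation}\label{Om}
\E|\Omega|\ge c\,r^{2d}\ga^{\sigma(\beta)-2\beta}.
\end{equation}

From now on we work on $\cG$ and assume $\Omega\ne\emptyset$. On the ball
$|y|\le r^{1/2}$ the jet $g_y$ varies by $o(1)$. So $g_y$ and
$(\partial_yp)^{-1}$ are bounded there, and $y\mapsto p(y)$ is bi-Lipschitz
there, with deterministic constants. On the image of this ball $G$ is a
function of $p$, with derivatives of orders $1,\dots,N+1$ bounded by $K^C$.

\smallskip
\emph{Step 2: the field in momentum space.} Let $0\le\chi\le1$ be smooth,
supported in $|x|\le1$, and equal to $1$ on $|x|\le1/2$. Put
\[
f(x)=\chi\Big(\frac{x-q(0)}r\Big)\Psi(x),\qquad
\cF f(p)=(2\pi\ga)^{-d/2}\int e^{-ip\cdot x/\ga}f(x)\,dx .
\]
We claim that, uniformly for $p_1=p(y_1)$ with $|y_1|\le2r^2$,
\begin{equation}\label{wkb}
\cF f(p_1)=e^{-iG(p_1)/\ga}\big(a_*+o(1)\big),\qquad |a_*|\ge c,
\end{equation}
where $a_*$ does not depend on $y_1$.

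By (\ref{far}) we may shrink $\cG$, keeping it overwhelming, so that the
packets with $|y|>1/r$ contribute $o(1)$. The Schwartz seminorms of
$\chi((q(y)+\sqrt\ga\xi-q(0))/r)\,u(\xi;y)$ are bounded by those of $u$.
Hence the other packets contribute $o(1)$ in total, except for those with
\[
|q(y)-q(0)|\le2r\qquad\text{and}\qquad|p(y)-p_1|\le\ga^{2/5}.
\]
For these, $(q,p)(y)$ is within $3r$ of $(q,p)(0)$. The bound on
$D\varphi^{-1}$ gives $|y|\le CKr\le r^{1/2}$, and the bi-Lipschitz
property then gives $|y-y_1|\le C\ga^{2/5}$. Conversely, if
$|y-y_1|\le C\ga^{2/5}$, then $|q(y)-q(0)|\le r/4$, so the cutoff can be
removed with negligible error. With $\hat u$ the unitary Fourier transform
in $\xi$, we obtain
\[
\cF f(p_1)=(2\pi\ga)^{-d/2}\int_{|y-y_1|\le C\ga^{2/5}}
e^{i[S(y)-p_1\cdot q(y)]/\ga}\,
\hat u\Big(\frac{p_1-p(y)}{\sqrt\ga};y\Big)dy+o(1).
\]

At $y_1$ the function $S-p_1\cdot q$ equals $-G(p_1)$. By (\ref{dS}) its
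gradient vanishes there, and its Hessian is $(\partial_yq)^T\partial_yp$.
Substitute $y=y_1+\sqrt\ga\,\eta$ and expand. Since $\hat u$ decays
rapidly, the error is $O(K^C\sqrt\ga)$. Replacing $y_1$ by $0$ in the
remaining integral costs $O(K^Cr^2)$. Replacing $u$ by $u^0$ costs at most
\[
C\|\hat u-\hat u^0\|_1\le C\|u-u^0\|_2^{1/2}\|u-u^0\|_{H^4}^{1/2}
\le K^C\ga^{1/8}.
\]
This proves the formula in (\ref{wkb}) with
\[
a_*=(2\pi)^{-d/2}\int e^{\frac i2\,q'\eta\cdot p'\eta}\,
\hat u^0(-p'\eta;0)\,d\eta ,
\]
where $q',p'$ are the derivatives at $y=0$. This is $A_0(0)$ times an
absolutely convergent Gaussian integral, so it is not zero. Its modulus is
a continuous function of the linear part of $g_0$, which stays in a fixed
compact set on which $p'$ is invertible. Hence $|a_*|\ge c$.

\smallskip
\emph{Step 3: the energy in bright regions.} Let $y\in\Omega$, and let $R$
be the rectangle associated with $P'_{y,0}$. The Taylor remainder of $G$ on
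$p(y)+R$ is at most $K^C\ga^{(k+2)/(k+1)}\le\ga/4$. Therefore
\[
|G(p(y)+\eta)-G(p(y))-q(y)\cdot\eta|\le\ga/2,\qquad\eta\in R .
\]
Since $\ga^{w_1}=o(r^2)$, formula (\ref{wkb}) holds on $p(y)+R$. Rescale a
fixed bump function to a function $\phi\ge0$ supported in $R$, with
$\int\phi=1$ and $\|\phi\|_\infty+\|\hat\phi\|_1\le C/|R|$. The linear
functional
\[
\ell(h)=\int\cF h(p(y)+\eta)\,e^{iq(y)\cdot\eta/\ga}\phi(\eta)\,d\eta
\]
then satisfies $|\ell(f)|\ge|a_*|/2$. For bounded integrable $h$, Fubini's
theorem gives
\[
|\ell(h)|\le C\ga^{d/2}|R|^{-1}\|h\|_\infty=C\ga^\beta\|h\|_\infty .
\]
Let $f_1=f\,\mathbf 1\{|f|\ge c_1\ga^{-\beta}\}$. For small $c_1$ we have
$|\ell(f-f_1)|\le|a_*|/4$. Hence the average of $|\cF f_1|$ over $p(y)+R$
is at least $c$.

This holds for every $y\in\Omega$, with the same function $f_1$. Apply (C)
if $d=2$, or Young's inequality if $d=1$, and then Plancherel's theorem. We
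get
\[
|\Omega|\le C|p(\Omega)|\le C\log(1/\ga)\,\|f_1\|_2^2
\le C\log(1/\ga)\int_{|x|\le1/r}|\Psi|^2\,
\mathbf 1\{|\Psi|\ge c_1\ga^{-\beta}\}\,dx .
\]
The bound is trivial if $\Omega$ is empty, so it holds on all of $\cG$.
Take expectations and use (\ref{Om}). The supremum in the proposition is at
least $r^C\ga^{\sigma(\beta)-2\beta}$. Since $\ep$ is arbitrary and $c_1$
does not depend on it, the proof is complete.
\end{proof}

\subsection{Identification of the exponents}
Let $\beta\in[0,d/2)$, and let $m\ge4$ be the slope of a segment of
$\sigma$ that contains $\beta$. Then $\nu(m)=m\beta-\sigma(\beta)$.
Proposition~\ref{upper} and Chebyshev's inequality give the upper bound in
Theorem~\ref{thm2}. They also give, for $\delta>0$ and uniformly in $x$,
\[
\E\big[|\Psi|^2;\ |\Psi|\ge\ga^{-\beta-\delta}\big]
\le\ga^{(m-2)(\beta+\delta)}\,\E|\Psi|^m
\le\ga^{\sigma(\beta)-2\beta+2\delta-o(1)} .
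\]
For $\beta>0$ this is negligible compared with the bound in
Proposition~\ref{lower}. So that bound still holds when we restrict to
$|\Psi|<\ga^{-\beta-\delta}$. It follows that
\[
\sup_x\PP\{|\Psi(x)|\ge c_1\ga^{-\beta}\}\ge\ga^{\sigma(\beta)+2\delta+o(1)} .
\]
Let $\delta\to0$, apply the result to numbers slightly larger than a given
$\beta\ge0$, and use the continuity of $\sigma$. This proves
Theorem~\ref{thm2}.

Theorem~\ref{thm2} gives
$\sup_x\E|\Psi|^m\ge\ga^{-m\beta+\sigma(\beta)+o(1)}$ for all $m>0$ and all
$\beta\in[0,d/2)$. By (\ref{leg}) and Proposition~\ref{upper},
Theorem~\ref{thm1} follows. \qed

\appendix

\section{Proof of Lemma 1}

Expand $B(z,x)=\sum_le_l(x)b_l(z)$, with independent standard Brownian
motions $b_l$ and real functions $e_l$. By Assumption 1,
\begin{equation}\label{el}
\sum_l|\partial^\alpha e_l(x)|^2=\int\bk^{2\alpha}\Phi(\bk)\,d\bk<\infty .
\end{equation}

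(i) By (\ref{el}), the first two equations in (\ref{ray}) generate a smooth
flow of diffeomorphisms, whose inverse solves a backward equation of the
same form \cite[Chapter 4]{Ku}. Each derivative of positive order solves a
linear equation with bounded coefficients, forced by a polynomial in the
lower derivatives of positive order. By induction its moments are bounded
uniformly in the starting point. Moreover $p(z)-p(0)$ is a Brownian motion,
by homogeneity and L\'evy's theorem. Sobolev's inequality gives the
suprema.

(ii) Let $\mathcal H^n$ be the space with squared norm
$\sum_{|\alpha|+|\alpha'|\le n}\|x^\alpha\partial^{\alpha'}\psi\|_2^2$. The
free group is strongly continuous on it. By (\ref{el}), the map
$\psi\mapsto(e_l\psi)_l$ is bounded from $\mathcal H^n$ to
$\ell^2(\mathcal H^n)$. So for fixed $\ga$ the process $\psi^y$ lies in
every $\mathcal H^n$ and has finite moments. It depends linearly on its
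initial value, and hence smoothly on $y$. By (i), $u$ has the same
regularity. It remains to prove uniformity in $\ga$.

Substituting (\ref{packet}) into (\ref{eq}) and using (\ref{ray}) gives the
It\^o equation
\begin{equation}\label{u}
du=\Big(\frac i2\Delta_\xi-\frac12\sum_lW_l^2\Big)u\,dz+i\sum_lW_lu\,db_l,
\qquad
W_l=\int_0^1(1-t)\,\xi\cdot\nabla^2e_l(q+t\sqrt\ga\,\xi)\,\xi\,dt .
\end{equation}
Here $\nabla_\xi^2W_l=\nabla^2e_l(q+\sqrt\ga\,\xi)$, and $W_l$ vanishes to
second order at $\xi=0$. Hence, uniformly in $\ga$ and $q$,
\begin{equation}\label{W}
\Big(\sum_l|\partial_q^\alpha\partial_\xi^{\alpha'}W_l|^2\Big)^{1/2}
\le C\langle\xi\rangle^{(2-|\alpha'|)_+}.
\end{equation}
The initial value of $u$ is
\[
A_0(y+\sqrt\ga\,\xi)\exp\Big(-\frac{|\xi|^2}2
+i\int_0^1(1-t)\,\xi\cdot\nabla^2S_0(y+t\sqrt\ga\,\xi)\,\xi\,dt\Big).
\]
It and its $y$-derivatives have uniformly bounded Schwartz seminorms.

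Let $\mathcal A=\xi^\alpha\partial_\xi^{\alpha'}\partial_y^{\alpha''}$ with
$|\alpha|+|\alpha'|\le n$ and $|\alpha''|=j$. Let $\cE_{n,j}$ be the sum of
$\|\mathcal Au\|_2^2$ over all such $\mathcal A$. Put
$\mathcal A_l'=[\mathcal A,W_l]$ and $\mathcal A_l''=[\mathcal A_l',W_l]$.
In It\^o's formula the terms with an undifferentiated $W_l$ cancel, leaving
\begin{align*}
d\|\mathcal Au\|_2^2={}&\Big(\re\langle\mathcal Au,i[\mathcal A,\Delta_\xi]u\rangle
+\sum_l\big(\|\mathcal A_l'u\|_2^2
-\re\langle\mathcal Au,\mathcal A_l''u\rangle\big)\Big)dz\\
&+2\sum_l\re\langle\mathcal Au,i\mathcal A_l'u\rangle\,db_l .
\end{align*}
The commutator $[\mathcal A,\Delta_\xi]$ is a combination of operators of
the same type as $\mathcal A$. In $\mathcal A_l'$ and $\mathcal A_l''$,
every factor $W_l$ is differentiated. If only $\xi$-derivatives fall on
these factors, then by (\ref{W}) each factor costs at most
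$\langle\xi\rangle$ and removes at least one $\xi$-derivative from $u$.
Such terms are controlled by $\cE_{n,j}$, with deterministic constants. In
every other term, fewer than $j$ derivatives in $y$ remain on $u$, and the
coefficient is at most $\langle\xi\rangle^4$ times a polynomial in the
$y$-derivatives of $q$.

We use induction on $j$, for all $n$ at once. The drift of $\cE_{n,j}$ is
at most $C(\cE_{n,j}+\Xi)$, and its quadratic variation grows at rate at
most $C(\cE_{n,j}+\Xi)^2$. Here $\Xi$ is tame by (i) and the induction
hypothesis, and $\Xi=0$ for $j=0$. It\^o's formula for the powers of
$\cE_{n,j}$ and Gronwall's lemma show that $\cE_{n,j}$ is tame. Sobolev's
inequality in $y$ gives (ii).

(iii) The matrices $X,Y$ satisfy $dX=Y\,dz$ and $dY=\nabla^2B(dz,q)X$. So
$u^0$ solves (\ref{u}) with $W_l$ replaced by
$W_l^0=\frac12\xi\cdot\nabla^2e_l(q)\xi$. At $z=0$ we have
$\|u-u^0\|_2=O(\sqrt\ga)$. The norms of $u$ and $u^0$ are conserved, and
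\[
d\langle u,u^0\rangle=i\sum_l\langle(W_l-W_l^0)u,u^0\rangle\,db_l
-\frac12\sum_l\langle(W_l-W_l^0)^2u,u^0\rangle\,dz .
\]
Since $\sum_l|W_l-W_l^0|^2\le C\ga|\xi|^6$, part (ii) and Burkholder's
inequality show that $\ga^{-1/2}\|u-u^0\|_2^2$ is tame. \qed

\section{Proof of Lemma 2}

\emph{Step 1: a diffusion on a group.} Let $\sG$ be the group of jets of
order $N-1$ of symplectic maps of $\R^{2d}$ that fix the origin. Its Lie
algebra consists of the polynomials in $(q,p)$ with terms of degrees
$2,\dots,N$, under the truncated Poisson bracket. It is the semidirect
product of $\mathrm{Sp}(2d,\R)$ and a simply connected nilpotent group.
Hence it is connected and unimodular, and its Haar measure $\mathfrak m$
satisfies $\mathfrak m\{|g|\le K\}\le CK^C$. For $V\in\cP_2$ we call
$k_V(q,p)=(q,p+\nabla V(q))$ a kick.

Put $B_\alpha(z)=\int_0^z\partial^\alpha B(dz',q(z'))$ for
$1\le|\alpha|\le N$. By homogeneity and L\'evy's theorem, these form a
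Brownian motion whose law does not depend on $y$. It is nondegenerate,
because for real $(c_\alpha)\ne0$
\[
\E\Big(\sum c_\alpha B_\alpha(1)\Big)^2
=\int\Big|\sum c_\alpha(i\bk)^\alpha\Big|^2\Phi(\bk)\,d\bk>0 .
\]
Subtract the equations of the ray from those of nearby rays. This shows
that $g_y=h_zk_V$, where $V$ is the part of degrees $2,\dots,N$ of the
Taylor series of $S_0$ at $y$. Here $h_z$ is the right-invariant diffusion
on $\sG$, started at the identity, with Hamiltonian
\[
\tfrac12|p|^2dz-\sum_{2\le|\alpha|\le N}\frac{q^\alpha}{\alpha!}\circ dB_\alpha .
\]
By Assumption 2, $k_V$ stays in a compact set as $y$ varies.

\smallskip
\emph{Step 2: $h_z$ has a bounded smooth density.} Bracketing $q_iq_j$
twice with $|p|^2/2$ gives a multiple of $p_ip_j$. These two families
generate $\mathfrak{sp}(2d,\R)$. The homogeneous polynomials of degree $n$
form an irreducible module over this algebra, and it contains $q_1^n$. So
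the parabolic H\"ormander condition holds. By \cite{Ho}, the forward
equation is hypoelliptic, and $h_z$ has a smooth density $\rho_z$ with
respect to $\mathfrak m$.

The solutions of the forward equation in $L^1((z/2,2z)\times\sG)$ form a
Banach space of smooth functions. By the closed graph theorem, evaluation
at $(z,\mathrm{id})$ is bounded on it. Every right translate of $\rho$
belongs to this space and has the same norm. Hence $\rho_z$ is bounded.

\smallskip
\emph{Step 3: $\rho_z$ is positive everywhere.} By the support theorem
\cite{SV}, the support of the law of $h_z$ contains every finite product of
kicks and free flights $(q,p)\mapsto(q+tp,p)$ with positive durations that
add up to $z$. A flight of duration $t$ between two kicks with
$V=-|q|^2/2t$ gives
\[
r_t(q,p)=(tp,-q/t),\qquad r_t^4=\mathrm{id}.
\]
So the identity, every kick, and every map
\[
r_tk_Vr_t^3(q,p)=(q+t\nabla V(-tp),\,p)
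\]
can be produced in any prescribed positive time. The kicks and the maps of
this last form are two connected subgroups, whose Lie algebras are the
polynomials in $q$ and in $p$. By the computation in Step 2 they generate
$\sG$. Hence $h_z$ has full support for every $z>0$, and $\rho_{z/2}$ is
positive on a dense open set. It follows that
\[
\rho_z(g)=\int\rho_{z/2}(gh^{-1})\rho_{z/2}(h)\,\mathfrak m(dh)>0
\qquad\text{for all }g .
\]
Thus the density of $g_y$ is bounded above, and bounded below on compact
sets, uniformly in $y$.

\smallskip
\emph{Step 4: passage to generating functions.} We have
$P'_{y,\kappa}=\pi(g_y)$, where $\pi$ is the following continuous map on an
open subset of $\sG$. The image of $\{p=0\}$ under $g$ is, to order $N-1$,
the graph $q=\nabla\pi(g)(v)$, with $v=p-\kappa q$. For $H\in\cP_2$ let
$t_H\in\sG$ be the map $(q,v)\mapsto(q+\nabla H(v),v)$. Then
$\pi(t_Hg)=\pi(g)+H$.

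Let $F\subset\cP_2$ and $|H|\le1$. Left invariance gives
\[
\mathfrak m\{|g|\le K,\ \pi(g)\in F\}
\le\mathfrak m\{|g|\le CK^C,\ \pi(g)\in F+H\}.
\]
Averaging over $H$ bounds the left side by $CK^C|F|$.

The linear part of $P_{y,\kappa}$ has the coefficient vector
\[
q=y+z\nabla S_0(y)+\int_0^z(B_\alpha(z'))_{|\alpha|=1}\,dz' .
\]
The paths $(B_\alpha)_{|\alpha|\ge2}$ determine $g_y$. Conditionally on
them, $q$ is Gaussian with a fixed nondegenerate covariance, so its
conditional density is bounded. Fubini's theorem now gives (i).

For (ii) let $\kappa=0$. At $r_1$ the map $\pi$ is defined and vanishes.
Choose a compact neighborhood $\mathcal K$ of $r_1$ on which $\pi$ is
defined and $|\pi|\le1$. Put
$\mathcal K'=\{t_Hg:g\in\mathcal K,\ |H|\le2\}$. This set is compact, and
$(\partial_yp)^{-1}$ is bounded when $g_y\in\mathcal K'$, because $t_H$
does not change $p$. For $F$ in the unit ball and $|H|\le2$,
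\[
\mathfrak m\{g\in\mathcal K':\pi(g)\in F\}
\ge\mathfrak m\{g\in\mathcal K:\pi(g)+H\in F\}.
\]
The integral of the right side over $|H|\le2$ is
$\mathfrak m(\mathcal K)|F|$. Together with Step 3 this proves (ii). \qed

\end{document}
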